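\documentclass[12pt,leqno]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\par\bigskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title{On the transcendence of the coefficients of mock modular forms of weight $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Bruinier and Ono have conjectured (\cite{BO}) that a positive proportion of the coefficients of a mock modular form of weight $1/2$ are transcendental, unless its shadow is a linear combination of unary theta series. For certain forms attached to newforms of prime level they found $\gg X^{1-\epsilon}$ transcendental coefficients among the first $X$. We prove the conjecture for all congruence subgroups, and in a stronger form: a positive proportion of the coefficients are \emph{linearly independent} over $\Qb$. In particular, every mock modular form of weight $1/2$ with algebraic coefficients is a mock theta function.
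\end{abstract}

\section{Introduction}

Let $\Gamma\subset\Gamma_1(4)$ be a congruence subgroup. For $\tau$ in the upper half-plane put $v=\Im\tau$ and $q=e^{2\pi i\tau}$. By a \emph{harmonic Maass form} on $\Gamma$ we mean a smooth function $f$ which transforms under $\Gamma$ like $\theta=\sum q^{n^2}$, is annihilated by the Laplacian of weight $1/2$, and at each cusp differs from a finite Fourier sum by an exponentially decaying function (see \cite{BF}, \cite{BO}). It has an expansion
$$f=\sum_{n\gg-\infty}c^+(n)q^n+\sum_{n<0}c^-(n)\,\Gamma(\tfrac12,4\pi|n|v)\,q^n,$$
where $n$ runs over rational numbers with bounded denominator. The first sum $f^+$ is called a \emph{mock modular form}. Its \emph{shadow}
$$\xi f=-\sum_{n>0}\sqrt{4\pi n}\ \overline{c^-(-n)}\,q^n$$
is a cusp form of weight $3/2$. Let $\Theta$ be the complex span of the unary theta series
$$\sum_{n\equiv a\,(b)}n\,q^{tn^2}\qquad(a,b\in\Z,\ b\ge1,\ t\in\Q_{>0}).$$
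If $\xi f\in\Theta$, then $f^+$ is called a \emph{mock theta function}. Ramanujan's examples are of this kind.

\medskip
Bruinier and Ono conjectured (\cite{BO}, Sect.~1) that if $f$ is a harmonic Maass form on $\Gamma_0(N)$ with algebraic principal parts and $\xi f\notin\Theta$, then
\begin{equation}\label{conj}
\#\{0<n<X:\ c^+(n)\ \mbox{is transcendental}\}\gg_f X.
\end{equation}
For particular forms $f$ attached to newforms $G$ of weight $2$, they related the transcendence of a coefficient to the non-vanishing of the central derivative of a quadratic twist of $L(s,G)$. In prime level, using \cite{PP}, they deduced (\ref{conj}) for these forms with $X^{1-\epsilon}$ in place of $X$. Bruinier \cite{Br} expressed the same coefficients by periods, and Cheng and Duncan \cite{CD} showed that an optimal mock Jacobi form whose shadow is not of theta type has transcendental coefficients. When $G$ has rational coefficients, the criterion of \cite{BO} can now be combined with the recently announced proof of Goldfeld's conjecture (\cite{O1}, building on \cite{Sm}). This leaves out newforms with irrational coefficients, as well as general shadows. Moreover, all these results concern one coefficient at a time.

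\medskip
Here we prove (\ref{conj}) for every harmonic Maass form with $\xi f\notin\Theta$, on any congruence subgroup and with no condition on the principal parts. In fact we show that the coefficients up to $X$ span a $\Qb$-vector space of dimension $\gg X$.

\medskip
The proof has three ingredients. The first is Waldspurger's theory, by which $f$ can be compared, on a suitable arithmetic progression, with one standard form. The second is an extension to irrational residues of the theorem of Scholl and Waldschmidt (\cite{Sc}, \cite{Wa}) on canonical differentials of the third kind; we derive it from W\"ustholz's analytic subgroup theorem and apply it to the differentials constructed in \cite{BO}. The third is the non-vanishing of a positive proportion of twisted central derivatives for an arbitrary newform of weight $2$. We know of no reference for this and therefore prove it, relying on a method of Li \cite{Li}.

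\medskip
The results are stated in Section 2 and proved in Section 3, except for the non-vanishing statement (Proposition \ref{nv}). Sections 4 and 5 are devoted to the latter and can be read independently.

\section{Statement of results}

For a harmonic Maass form $f$ put
$$r_f(X):=\dim_{\Qb}\ \sum_{n\le X}\Qb\,c^+(n).$$
Trivially $r_f(X)\ll_f X$. It turns out that only the two extreme rates of growth occur.

\begin{thm}\label{main}
Let $f$ be a harmonic Maass form of weight $1/2$ on a congruence subgroup. If $\xi f\in\Theta$, then $r_f(X)$ is bounded. If $\xi f\notin\Theta$, then $r_f(X)\gg_f X$ for all large $X$.
\end{thm}

\begin{cor}\label{cor}
Let $f$ be as in Theorem \ref{main}.

(a) If $\xi f\notin\Theta$, then (\ref{conj}) holds.

(b) If $c^+(n)$ is algebraic for all $n$ outside a set of density zero, then $f^+$ is a mock theta function.
\end{cor}

The first assertion of Theorem \ref{main} is essentially known \cite{BS}. Forms with values in a Weil representation are covered by applying the results to their components. We make no claim about the exact density in (\ref{conj}). Nor do we consider the companion conjecture of \cite{BO} on the non-vanishing of the $c^-(n)$, which is a statement about the cusp form $\xi f$ alone.

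\section{Proof of Theorem \ref{main}}

If $\xi f=0$, then $r_f$ is bounded. Indeed, the product of $f\theta$ with a high power of the discriminant function is a cusp form of integral weight on some $\Gamma(N)$, and such forms are spanned by forms with rational coefficients (\cite{Sh1}, Thm.~3.52). Consequently,
\begin{equation}\label{shadow}
r_{f_1}(X)\le r_{f_2}(X)+O(1)\qquad\mbox{if }\ \xi f_1\in\C\,\xi f_2.
\end{equation}
By \cite{BS}, Sect.~4, every unary theta series is a multiple of the shadow of a mock modular form with rational coefficients. Subtracting a linear combination of such forms from $f$, we obtain the first assertion of the Theorem.

\medskip
From now on let $g:=\xi f\notin\Theta$. Call an operator \emph{elementary} if it is a finite $\Qb$-linear combination of substitutions $\tau\mapsto\alpha\tau+\beta$ with $\alpha\in\Q_{>0}$, $\beta\in\Q$. An example is $U(m)$, which replaces the $n$-th coefficient by the $mn$-th; it satisfies $\xi(f|U(m))=m^{-1/2}(\xi f)|U(m)$. For forms with integral exponents, we denote by $f[Q]$ the part of $f$ with exponents $\equiv-1$, and by $g[Q]$ the part of $g$ with exponents $\equiv1\pmod Q$. These operators are elementary too, and $\xi(f[Q])=g[Q]$.

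If $f'$ is the image of $f$ under an elementary operator, then $f'$ is a harmonic Maass form on a congruence subgroup, and $r_{f'}(X)\le r_f(cX)$ for some $c>0$. So it suffices to prove the lower bound for one such $f'$.

Each of the above substitutions maps $\Theta$ onto itself and is a multiple of an isometry for the normalized Petersson product. After rescaling $\tau$ and applying some $U(m)$, we may therefore assume that $f$ is on $\Gamma_1(N)$ with $4|N$, and that the component of $g$ orthogonal to $\Theta$ has non-zero \emph{first} coefficient.

\medskip
We write the character of a form on $\Gamma_0(N)$ as $\psi\cdot\leg{-4}{\cdot}$ with $\psi$ odd. For $p\nmid N$ let $T_p$ be Shimura's operator $T(p^2)$ (\cite{Sh2}), multiplied by $\bar\psi(p)$ in weight $3/2$ and by $p\bar\psi(p)$ in weight $1/2$. Its effect on coefficients is, respectively,
\begin{align*}
b(n)&\mapsto\bar\psi(p)b(p^2n)+\leg np b(n)+\psi(p)p\,b(n/p^2),\\
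c(n)&\mapsto\bar\psi(p)p\,c(p^2n)+\leg{-n}p c(n)+\psi(p)c(n/p^2).
\end{align*}
We extend $T_p$ linearly to forms on $\Gamma_1(N)$. It commutes with $\xi$. The $T_p$ are simultaneously diagonalizable on $S_{3/2}(\Gamma_1(N))$. On theta series their eigenvalues are $\pm(1+p)$. By the Shimura correspondence, the orthogonal complement of the theta series is the direct sum of spaces $S(N,G)$ on which $T_p=a_G(p)$. Here $G=\sum a_G(n)q^n$ runs over newforms of weight $2$ with trivial character (the Shimura lifts twisted by $\bar\psi$).

Decompose $g$ according to characters and systems of eigenvalues. Some component $g_*\in S(N,G)$ has non-zero first coefficient. Let $M$ be the level of $G$, and enlarge $N$ so that $16M^2|N$.

\begin{lemma}\label{separate}
If $Q$ is sufficiently divisible, some elementary operator takes $f$ to a form $f'$ with $\xi f'=g_*[Q]$.
\end{lemma}

\begin{pf}
Consider a component of $g$ with coefficients $b(n)$, character given by $\psi$, and eigenvalues $a(p)$. If $\leg np=1$, then $b(p^{2j}n)=\mu(p^j)b(n)$, where
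$$\sum_{j\ge0}\mu(p^j)x^j=\frac{1-\psi(p)x}{1-\psi(p)a(p)x+\psi(p)^2px^2}.$$
Write $\mu_*$ for the function belonging to $g_*$. Since $|a_G(p)|\le2\sqrt p$, the fraction for $g_*$ is in lowest terms. Hence the fraction of another component differs from it whenever the pairs $(\psi(p),a(p))$ differ. This happens for infinitely many $p$, by Dirichlet's theorem and strong multiplicity one.

For the remaining components $g_1,\dots,g_s$ we can thus choose powers $l_1,\dots,l_s$ of distinct primes with $\mu_i(l_i)\ne\mu_*(l_i)$. If these primes divide $Q$, then
$$\Big(g\,\Big|\prod_i\big(U(l_i^2)-\mu_i(l_i)\big)\Big)[Q]$$
is a non-zero algebraic multiple of $g_*[Q]$. It is the shadow of the image of $f$ under an elementary operator.
\end{pf}

All $L$-functions will be normalized to have their centre at $1/2$.

\begin{lemma}\label{wald}
We have $L(\frac12,G)\ne0$. If $2N|Q$, then $g'[Q]\in\C\,g_*[Q]$ for every $g'\in S(N,G)$.
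\end{lemma}

\begin{pf}
Let $\Psi$ be the standard character of $\mathbb A/\Q$ and $\Psi_n(x)=\Psi(nx)$. We use the following results of Waldspurger (\cite{W1}, \cite{W2}, \cite{W3}; see \cite{BM}, Sect.~3, for a summary).
\begin{itemize}
\item The space of genuine cusp forms on $Mp_2(\mathbb A)$ orthogonal to the unary theta series has multiplicity one. The forms in $S(N,G)$ lie in the sum of those constituents $\sigma$ which correspond, relative to $\Psi$, to the representation $\pi$ of $PGL_2(\mathbb A)$ generated by $G$.
\item Each $\sigma_v$ belongs to a packet determined by $\pi_v$. Exactly one member of the packet has a $\Psi_v$-Whittaker functional, and this functional is unique up to scalars. If $\pi_v$ is unramified, the packet has only one member.
\item If the $\Psi$-th Fourier coefficient is non-zero on $\sigma$, then $L(\frac12,\pi)\ne0$.
\end{itemize}
The last statement, applied to $g_*$, gives the first claim.

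Let $n\equiv1\pmod Q$ be positive. Then $n$ is a square in $\Q_v$ for $v|N\infty$. If the $\Psi_n$-th coefficient is non-zero on $\sigma$, it follows that $\sigma_v$ is the $\Psi_v$-generic member of its packet at these places. Hence $\sigma$ is one particular representation $\sigma_0$, independent of $n$.

The component of $g'$ in $\sigma_0$ is the tensor product of the lowest weight vector at $\infty$, the spherical vectors at $p\nmid N$, and a vector $w\in\bigotimes_{p|N}\sigma_{0,p}$ of level $\Gamma_1(N)$. Fix a non-zero $\Psi$-Whittaker functional $W$ on the last space. By uniqueness, the $n$-th coefficient of $g'$ equals $c_nW(d_nw)$, where $c_n$ does not depend on $g'$ and $d_n$ lifts $\mathrm{diag}(\sqrt n,1/\sqrt n)$. We may choose $\sqrt n\equiv1\pmod N$, and then $d_n$ acts by a sign on all vectors of level $\Gamma_1(N)$. So $g'[Q]$ is $W(w)$ times a series independent of $g'$. As $g_*[Q]\ne0$, the second claim follows.
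\end{pf}

By (\ref{shadow}) and Lemmas \ref{separate} and \ref{wald}, it is enough to find \emph{one} harmonic Maass form $h$ such that, for every sufficiently divisible $Q$,
\begin{equation}\label{goal}
\xi h\in S(N,G)\qquad\mbox{and}\qquad r_{h[Q]}(X)\gg X.
\end{equation}

\medskip
Let $\rho$ be the Weil representation on $\C[\Z/2M\Z]$ under which the series $\theta_r=\sum_{n\equiv r\,(2M)}nq^{n^2/4M}$ transform. By \cite{BF}, Prop.~3.11, there is a harmonic Maass form $F=(F_r)$ of weight $1/2$ for $\bar\rho$, with $F_{-r}=-F_r$ and
$$F_r^+=\sum_{\Delta\equiv r^2\,(4M)}C(\Delta,r)\,q^{-\Delta/4M},$$
whose only non-zero coefficients with $\Delta>0$ are $C(1,\pm1)=\pm1$. Averaging $F(\tau)$ and $\overline{F(-\bar\tau)}$, we may assume that all $C(\Delta,r)$ are real.

For an odd character $\psi$ modulo $2M$, the form $\sum_r\psi(r)F_r(4M\tau)$ has level $16M^2$ and character $\psi\cdot\leg{-4}\cdot$. This follows from the transformation law of $\sum_r\bar\psi(r)\theta_r(4M\tau)$ (\cite{Sh2}, Sect.~2), because the $\theta_r$ with $0<r<M$ are linearly independent. Therefore $T_p$ acts on the forms $F_r(4M\tau)$ with $(r,2M)=1$ by
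\begin{equation}\label{heckeC}
C(\Delta,r)\mapsto p\,C(p^2\Delta,pr)+\leg\Delta pC(\Delta,r)+C(\Delta/p^2,r/p).
\end{equation}

Choose a polynomial $\Pi$ in the $T_p$ $(p\nmid N)$, with real algebraic coefficients, which projects $S_{3/2}(\Gamma_1(N))$ onto $S(N,G)$ and $S_2(\Gamma_0(M))$ onto $\C G$. We take
$$h:=F_1(4M\tau)\,|\,\Pi.$$
Then $\xi h\in S(N,G)$. For squarefree $D<0$ with $D\equiv1\pmod{8M}$, let $\chi_D=\leg D\cdot$ and let $x_D\in\mathbb R$ be the coefficient of $q^{|D|}$ in $h^+$.

\medskip
Call a differential on a compact Riemann surface \emph{canonical} if it has at most simple poles and all its periods on the complement of the poles are purely imaginary. Equivalently, it is $\partial\Phi$ for a real harmonic function $\Phi$ with logarithmic singularities. On $X_0(M)$ such differentials form a real vector space which is stable under the Hecke operators.

Let $P_D$ be the sum of the Heegner points on $X_0(M)$ belonging to the positive definite forms $[Ma,b,c]$ of discriminant $D$ with $b\equiv1\pmod{2M}$. This divisor is defined over $\Q(\sqrt D)$, and its conjugate $\bar P_D$ is its image under the Fricke involution. By \cite{BO}, Thm.~5.4, applied to $F$, there is a canonical differential $\eta_D$ on $X_0(M)$ whose residue divisor is a non-zero rational multiple of $P_D-\bar P_D$ and whose expansion at $\infty$ is
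$$\eta_D=i\sqrt{|D|}\sum_{n\ge1}A(n)q^n\frac{dq}q,\qquad A(n)=\sum_{d|n}\chi_D(d)\,e(n/d),$$
where $e(n)=nC(Dn^2,n)$. For $n$ prime to $N$, the substitution (\ref{heckeC}) takes $e(n)$ to $e(pn)+pe(n/p)$ if $p|n$, and to $e(pn)+\chi_D(p)e(n)$ otherwise. It therefore takes $A(n)$ to $A(pn)+pA(n/p)$, which is the action of $T_p$ in weight $2$. We conclude that
\begin{equation}\label{first}
\mbox{the first coefficient of }\eta_D|\Pi\mbox{ is }i\sqrt{|D|}\,x_D.
\end{equation}

For integral residues, the next lemma is the theorem of Scholl and Waldschmidt. The device of pairing a group with its complex conjugate is also used in \cite{BK}.

\begin{lemma}\label{wust}
Let $\Omega$ be a canonical differential on a smooth projective curve, both defined over $\Qb$. Then $\Omega$ is a linear combination of differentials $du/u$, where the $u$ are rational functions defined over $\Qb$.
\end{lemma}

\begin{pf}
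Let $U$ be the complement of the poles and $\iota:U\to\mathcal A$ the map to the generalized Jacobian. Thus $\mathcal A$ is an extension of the Jacobian $\mathcal J$ by a torus, its period lattice is $\Lambda=H_1(U,\Z)$, and $\Omega=\iota^*\ell$ for a linear form $\ell$ on $\mathrm{Lie}\,\mathcal A$ defined over $\Qb$. Let $\bar{\mathcal A}$ be the complex conjugate group. By hypothesis, the linear form $\ell\oplus\bar\ell$ vanishes on the periods $(\lambda,\bar\lambda)$ of $\mathcal A\times\bar{\mathcal A}$, for $\lambda\in\Lambda$.

The analytic subgroup theorem (\cite{Wu}; \cite{HW}, Ch.~6) states the following. If a $\Qb$-subspace of the Lie algebra of a commutative algebraic group over $\Qb$ contains, after complexification, a logarithm of an algebraic point, then this logarithm is tangent to an algebraic subgroup over $\Qb$ whose Lie algebra lies in the subspace. We apply this to a basis of $\Lambda$ and add the resulting subgroups. We get a connected subgroup $\mathcal B\subset\mathcal A\times\bar{\mathcal A}$ whose Lie algebra is annihilated by $\ell\oplus\bar\ell$ and contains all $(\lambda,\bar\lambda)$.

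By the Hodge decomposition, the images of the $(\lambda,\bar\lambda)$ span $\mathrm{Lie}(\mathcal J\times\bar{\mathcal J})$ over $\C$. So $\mathcal B$ maps onto $\mathcal J\times\bar{\mathcal J}$, and $(\mathcal A\times\bar{\mathcal A})/\mathcal B$ is a torus. The invariant differential $\ell\oplus\bar\ell$ comes from this torus, hence is a linear combination of logarithmic differentials of characters. Now pull back by $(\iota,0)$.
\end{pf}

\begin{lemma}\label{indep}
The numbers $x_D$ for which $L'(\frac12,G\otimes\chi_D)\ne0$ are linearly independent over $\Qb$.
\end{lemma}

\begin{pf}
Suppose that $\sum\beta_Dx_D=0$. As the $x_D$ are real, we may assume that the algebraic numbers $\beta_D$ are real. Then
$$\Omega:=\sum\beta_D|D|^{-1/2}\,\eta_D|\Pi$$
is canonical, and its first coefficient vanishes by (\ref{first}).

We pass from this coefficient to all of $\Omega$ by splitting off a holomorphic differential, as in \cite{BO}, Sect.~7, and \cite{KM}, Sect.~3. Since Heegner points are algebraic, each $\eta_D$ is the sum of a differential defined over $\Qb$ and a holomorphic one. By the choice of $\Pi$ we get $\Omega=\zeta+x\,G\,dq/q$, with $\zeta$ defined over $\Qb$ and $x\in\C$. Comparing first coefficients shows that $x$ is algebraic. Thus $\Omega$ is defined over $\Qb$.

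By Lemma \ref{wust}, the residue divisor of $\Omega$ vanishes in $J_0(M)(\Qb)\otimes\C$. Its class is a sum of non-zero multiples of the elements $\beta_D\,\Pi[P_D-\bar P_D]$. The group $Gal(\Qb/\Q)$ acts on these through the distinct characters $\chi_D$, so each of them is zero.

Finally let $y_D=[P_D-\deg(P_D)\infty]$. By Gross and Zagier (\cite{GZ}, Thm.~I.6.3), the height of $\Pi y_D$ is a non-zero multiple of $L(\frac12,G)L'(\frac12,G\otimes\chi_D)$. Hence $\Pi y_D\ne0$ by Lemma \ref{wald}. Since $L(\frac12,G)\ne0$, the Fricke involution acts on $G$ by $-1$. As $(0)-(\infty)$ is torsion, we find $\Pi[P_D-\bar P_D]=2\Pi y_D\ne0$. So all $\beta_D$ vanish.
\end{pf}

The last step is supplied by the following result, to be proved in Section 5.

\begin{prop}\label{nv}
Let $G$ be a newform of weight $2$ on $\Gamma_0(M)$ with root number $+1$, and let $8M|Q$. For large $X$ there are $\gg X$ squarefree $D\equiv1\pmod Q$ in $[-2X,-X]$ with $L'(\frac12,G\otimes\chi_D)\ne0$.
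\end{prop}

For these $D$ the numbers $x_D$ are coefficients of $h[Q]$. Lemma \ref{indep} now gives (\ref{goal}), and Theorem \ref{main} follows.

\bigskip
As for Corollary \ref{cor}, the algebraic coefficients together contribute at most $1$ to $r_f(X)$, and only finitely many coefficients have $n\le0$. This gives (a), and (a) implies (b).

\section{Mean squares of quadratic twists}

Fix $G$ and $Q$ as in Proposition \ref{nv}; implied constants may depend on them. From now on the positive integers $n,\ell$ and the primes $p$ are prime to $Q$, unless otherwise stated. Put $\lambda(n)=a_G(n)/\sqrt n$, and for $m\in\Z$ let
$$\cL(s,m)=\sum_n\lambda(n)\leg mn n^{-1/2-s}=\prod_p\cL_p(s,m).$$
This function is entire. We use the following standard facts (see \cite{IK}, Ch.~5): $|\lambda(p)|\le2$; $\sum_{p\le x}\lambda(p)^2/p=\log\log x+O(1)$; the function $L(s,\mathrm{sym}^2G)$ is entire and of polynomial growth in vertical strips; and $1/\zeta(s)$ and $1/L(s,\mathrm{sym}^2G)$, as well as each of their derivatives, are holomorphic and polynomially bounded on $\Re s\ge1$. Omitting the Euler factors dividing $Q$, set
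\begin{align*}
\cZ_1(s)&=L(1+2s,\mathrm{sym}^2G),\\
\cZ_2(s_1,s_2)&=\zeta(1+s_1+s_2)L(1+s_1+s_2,\mathrm{sym}^2G)\cZ_1(s_1)\cZ_1(s_2).
\end{align*}

Let $\E$ denote the average over $m\in\widehat\Z$ with respect to Haar measure. The symbols $\leg mp$ are then independent, symmetric, and zero with probability $1/p$. Expanding to second order, we find for $\nu=1,2$ that
\begin{equation}\label{euler}
\E\prod_{r=1}^\nu\cL_p(s_r,m)=\cZ_{\nu,p}\cdot\big(1+O(p^{-6/5})\big)\qquad(\Re s_r\ge-\tfrac15),
\end{equation}
where $\cZ_{\nu,p}$ is the Euler factor of $\cZ_\nu$ at $p$.

\medskip
With a constant $A$ to be chosen below, define for real $y,u$
\begin{align*}
V(m;y,u)&=\int_{\mathbb R}\cL(it,m)\,e^{iyt-(t-u)^2}dt,\\
V^\sharp(m;y,u)&=\iint\frac{|V(m;y+y',u+u')|}{(1+|y'|)^2(1+|u'|)^{A+2}}\,dy'du'.
\end{align*}
Say that a function $h(t)$ is \emph{concentrated at $u$} if it and its first two derivatives are $\ll_B(1+|t-u|)^{-B}$ for every $B$. For such $h$,
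\begin{equation}\label{point}
\int\cL(it,m)e^{iyt}h(t)\,dt\ll V^\sharp(m;y,u).
\end{equation}
To see this, insert $1=\sqrt{2/\pi}\int e^{-2(t-u-u')^2}du'$, and write $h(t)e^{-(t-u-u')^2}$ as a Fourier integral $\int c(y',u')e^{iy't}dy'$. Two integrations by parts give $c(y',u')\ll_B(1+|y'|)^{-2}(1+|u'|)^{-B}$. The same argument applies to a function of two variables, with up to two derivatives in each, and yields a product of two factors $V^\sharp$.

Part (a) of the next lemma is a version of Li's inequality (\cite{Li}, Prop.~3.2), which is stated there for level one. The proof follows his method: inflation by squares of primes, Poisson summation and the functional equation. For elliptic curves, versions with logarithmic losses are in \cite{O2}. The symbol $\sum^\flat$ denotes a sum over squarefree integers of either sign.

\begin{lemma}\label{li}
(a) We have $\sum^\flat_{|k|\le K}V^\sharp(k;y,0)^2\ll K$, uniformly in $y$.

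(b) Let $\kappa$ be holomorphic on $0\le\Re s\le5$, with $t\mapsto\kappa(\sigma+it)$ concentrated at $0$ uniformly in $\sigma$. For $Y>0$ let $I(m)=\frac1{2\pi i}\int_{(1)}\cL(s,m)Y^s\kappa(s)\,ds$. Then for $X\ge1$,
\begin{equation}\label{poisson}
\sum_{m\in\Z}e^{-\pi m^2/X^2}\leg m\ell|I(m)|^2=X\,\E\Big[\leg m\ell|I(m)|^2\Big]+O(\ell^5Y).
\end{equation}
\end{lemma}

\begin{pf}
Write $T=1+|u|$ and $B(K,y,u)=\sum^\flat_{K\le|k|<2K}|V(k;y,u)|^2$. Fix $K_1\ge1$, put $\omega(K)=K(1+K/K_1)^2$, and let $H$ be the least number such that
$$B(K,y,u)\le H\,\omega(K)\,T^A\qquad\mbox{for all }K\ge1,\ y,\ u.$$
The convexity bound $\cL(it,k)\ll|k|(1+|t|)$ shows that $H$ is finite if $A\ge2$. By Minkowski's inequality, the same bound holds for $V^\sharp$ up to a constant. No implied constant below depends on $K_1$ or $H$. We denote by $C\ge1$ a sufficiently large constant which is also independent of $A$.

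\medskip
\emph{Step 1.} We claim that, if $\kappa$ is concentrated at $u$ instead of $0$, the error in (\ref{poisson}) is
\begin{equation}\label{off}
\ll\ell^5\,H\,T^{A+C}\,\frac XY\,\omega(Y^2/X).
\end{equation}
By \cite{So}, Lemmas 2.3 and 2.6 (see also \cite{Li}, Sect.~2),
$$\sum_me^{-\pi m^2/X^2}\leg mn=\frac Xn\sum_{k\in\Z}\mathfrak g_k(n)\,e^{-\pi(kX/n)^2}.$$
Here $\mathfrak g_k$ is multiplicative. If $p^a\|k$ (with $a=\infty$ for $k=0$) and $b\ge1$, then $\mathfrak g_k(p^b)$ equals $p^b-p^{b-1}$ for even $b\le a$, equals $-p^a$ for even $b=a+1$, equals $\leg{kp^{-a}}pp^{a+1/2}$ for odd $b=a+1$, and is zero otherwise.

Open the square in (\ref{poisson}) and use this with $n=\ell n_1n_2$. The term $k=0$ is the main term. By Mellin inversion of the Gaussian, a term $k\ne0$ equals
$$\frac X{Y\sqrt\ell}\cdot\frac1{4\pi i}\int\pi^{-w/2}\,\Gamma\Big(\frac w2\Big)\Big(\frac{\ell Y^2}{|k|X}\Big)^wI_k(w)\,dw.$$
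We take $\Re w=\frac12$ if $|k|\le Y^2/X$, and $\Re w=4$ otherwise. With $\kappa^*(s)=\overline{\kappa(\bar s)}$, the inner factor is
\begin{align*}
I_k(w)&=\frac1{(2\pi i)^2}\int_{(1)}\!\int_{(1)}Z_k\,Y^{z_1+z_2}\,\kappa(w-\tfrac12+z_1)\,\kappa^*(w-\tfrac12+z_2)\,dz_1dz_2,\\
Z_k&=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{1/2+z_1}n_2^{1/2+z_2}}\,\frac{\mathfrak g_k(\ell n_1n_2)}{\sqrt{\ell n_1n_2}}.
\end{align*}
Write $k=k_1k_2^2$ with $k_1$ squarefree. As in \cite{SY} and \cite{Li}, we have
$$Z_k=\cL(z_1,k_1)\,\cL(z_2,k_1)\,\cZ_2(z_1,z_2)^{-1}\,\mathcal E_k(z_1,z_2),$$
where $\mathcal E_k$ is holomorphic and $\ll\ell k_2^{1/2}$ for $\Re z_r\ge-\frac1{20}$. To check this, put $x_r=p^{-z_r}$. If $p\nmid\ell k$, the Euler factor of $Z_k$ is $1+\lambda(p)\leg kp(x_1+x_2)p^{-1/2}$. Dividing by $\cL_p(z_1,k_1)\cL_p(z_2,k_1)$ leaves
$$1-\frac{\lambda(p)^2x_1x_2+(\lambda(p)^2-1)(x_1^2+x_2^2)}p+O(p^{-27/20}).$$
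If $p\|k$ and $p\nmid\ell$, we get the same expression without error term. In both cases the factor of $\mathcal E_k$ is $1+O(p^{-27/20})$. Now let $p|\ell k_2$, with $p^a\|k$, $p^c\|\ell$ and $p^d\|k_2$. From $|\mathfrak g_k(p^b)|\le p^b$, the factor is $\ll(a+2)^4p^{c/2+(a+1)/20}$. Since $a+1\le2c+4d$, the bound for $\mathcal E_k$ follows.

Move both lines to $\Re z_r=0$ and apply (\ref{point}) in two variables, bounding the derivatives of $\mathcal E_k$ by Cauchy's formula. This gives
$$I_k(w)\ll\ell k_2^{1/2}\,T^C(1+|w|)^C\prod_\pm V^\sharp(k_1;\log Y,\pm u-\Im w).$$
Sum over $K\le|k_1|<2K$ by Cauchy--Schwarz and integrate over $w$. With $K_0=Y^2/X$, the terms $k\ne0$ contribute
$$\ll\ell^5HT^{A+C}\frac XY\sum_{k_2\ge1}k_2^{1/2}\sum_{K=1,2,4,\dots}\omega(K)\min\Big\{\Big(\frac{K_0}{Kk_2^2}\Big)^{1/2},\Big(\frac{K_0}{Kk_2^2}\Big)^4\Big\}.$$
As $\omega(K)/K$ increases and $\omega(K)/K^3$ decreases, the inner sum is $\ll\omega(K_0/k_2^2)\le\omega(K_0)/k_2^2$. This proves (\ref{off}).

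\medskip
\emph{Step 2.} The function $V/2\pi$ is of the form $I$, with $\kappa(s)=e^{(s-iu)^2}$ and $Y=e^y$. We have $\E|V|^2\ll T^C$. For $Y\le1$ this is trivial. For $Y>1$, write $\E|V|^2$ as a double integral, use (\ref{euler}), and move the lines to $\Re s_2=\frac1{10}$ and $\Re s_1=-\frac15$. The only pole crossed is the simple one at $s_1=-s_2$.

Let $P$ be large and $P\le p\le2P$. From $\cL(s,kp^2)=\cL(s,k)/\cL_p(s,k)$ we get
$$|V(k;y,u)|\le|V(kp^2;y,u)|+\frac2{\sqrt P}\sum_{r=1,2}|V(k;y-r\log p,u)|.$$
Square this, sum over $k$, and average over $p$. The integers $kp^2$ are distinct, so by positivity we may apply Step 1 with $\ell=1$ and $X=KP^2$. If $Y\le K\sqrt P$, then $(X/Y)\omega(Y^2/X)\le\sqrt P\,\omega(K)$, and we obtain
$$B(K,y,u)\ll\frac{\log P}P\Big(KP^2T^C+HT^{A+C}\sqrt P\,\omega(K)\Big)+\frac{H\omega(K)T^A}P.$$
Now fix $A=7C$ and take $P=(RT)^{3C}$ with $R$ large. Then
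\begin{equation}\label{short}
B(K,y,u)\ll(R^A+H/R)\,\omega(K)T^A\qquad\mbox{if }\ e^y\le KRT.
\end{equation}

\medskip
\emph{Step 3.} Let $e^y>KRT$. For squarefree $k$, the functional equation reads
$$\cL(it,k)=|k|^{-2it}\,\frac{\Gamma(1-it)}{\Gamma(1+it)}\,\gamma_k(t)\,\cL(-it,k).$$
Here $\gamma_k$ collects the root number, the Euler factors at the primes dividing $Q$, and a power $c^{it}$ with $c\asymp1$. It is bounded uniformly in $k$, as are its derivatives. Hence, for $K\le|k|<2K$ and $y_0=2\log(KT)-y$, we have $V(k;y,u)=\int\cL(it,k)e^{iy_0t}h_k(t)\,dt$ with
$$h_k(t)=\Big(\frac{|k|}{KT}\Big)^{2it}\frac{\Gamma(1+it)}{\Gamma(1-it)}\,\gamma_k(-t)\,e^{-(t+u)^2}.$$
By Stirling's formula $h_k$ is concentrated at $-u$, uniformly in $k$ and $u$. So $V(k;y,u)\ll V^\sharp(k;y_0,-u)$.

Apply Minkowski's inequality to the integral defining $V^\sharp$. If $y'\le\log R$ and $1+|u'|\le R$, then $e^{y_0+y'}\le KT\le KR(1+|u'-u|)$, and (\ref{short}) applies. On the remaining region we use the definition of $H$, and the weight saves a factor $\log R$. Together with (\ref{short}), this shows that
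$$H\ll R^A+H/\log R.$$
Taking for $R$ a large constant, we get $H\ll1$. Now let $K_1\to\infty$. This gives (a), and (b) follows from (\ref{off}).
\end{pf}

\section{Proof of Proposition \ref{nv}}

We cut the series for $L'$ into pieces, and give a shorter mollifier to a piece as its length approaches $X$. This scheme is used in \cite{O2} for derivatives of high order, and mollifiers built from truncated exponentials go back to \cite{RS}. For the first derivative, we shall compare the initial piece with the later ones by means of a moment of order $4/7$.

\medskip
Put
$$y_j=e^{-j}\log X,\qquad j'=\lceil1.01j\rceil,\qquad j_*=\lfloor0.95\log\log X\rfloor.$$
Let $J$ be a large fixed integer. Implied constants will not depend on $J$, and $o(\cdot)$ refers to $X\to\infty$ with $J$ fixed. For $j\le j_*$ we have $y_j\ge(\log X)^{1/20}$ and $y_{j'}\gg(\log X)^{1/25}$. Write
$$\langle\phi\rangle=\frac1X\sum_me^{-\pi m^2/X^2}\phi(m),\qquad\|\phi\|_a=\langle|\phi|^a\rangle^{1/a}.$$
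Call $\phi$ \emph{short} if it is a linear combination, with coefficients $X^{O(1)}$, of symbols $\leg mn$ with $n\le X^{1-c}$, where $c=c(J)>0$. By Poisson summation, $\langle\phi\rangle=\E\phi+O_J(1/X)$ for such $\phi$.

Let
$$\cP_i(m)=\sum_{y_{i+1}<\log p\le y_i}\frac{\lambda(p)}{\sqrt p}\leg mp,\qquad E_i(x)=\sum_{r=0}^{2i}\frac{x^r}{r!}.$$
The sum of $1/p$ over each of these blocks of primes is bounded. For real $x$ we have $E_i(x)>0$ and
\begin{equation}\label{trunc}
|E_i(x)-e^x|\le e^{3|x|-2i}.
\end{equation}
For $J\le j\le j_*$ define the mollifier
$$\cM_j=\prod_{i\ge j'}E_i(-\cP_i).$$
It is a linear combination, with bounded coefficients, of symbols $\leg m\ell$ with $\log\ell\le\sum_{i\ge j'}2iy_i\le y_j/100$.

Let $\mathcal G$ be the set of $m$ such that $|\cP_i(m)|\le i/4$ for all $i\ge J$. For these $i$ the function $\cP_i^{2i}$ is short, and $\E\cP_i^{2i}\le(O(i))^i$ by Khintchine's inequality. Therefore
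\begin{equation}\label{good}
\langle1-1_{\mathcal G}\rangle\ll e^{-10J}+o(1).
\end{equation}
On $\mathcal G$, by (\ref{trunc}), we have $E_i(-\vartheta\cP_i)=e^{-\vartheta\cP_i}(1+O(e^{-i}))$ for $i\ge J$ and $0\le\vartheta\le1$.

\begin{lemma}\label{model}
Let $y=y_{j'}$ and $\nu\in\{1,2\}$. The function $\E\big[\cM_j^\nu\prod_{r\le\nu}\cL(s_r,m)\big]$ is the product of $\cZ_\nu$ and a function holomorphic for $\Re s_r\ge-1/y$. In this region it is
$$\ll|\cZ_\nu|\;y^{-\nu^2/2}\Big(1+y\sum_r|s_r|\Big)^{O(1)}.$$
For $\nu=1$ and $s_1=0$ its absolute value is $\gg y^{-1/2}$. This holds uniformly for any distribution under which the $\leg mp$ are independent, symmetric, and zero with probability at most $1/p$.
\end{lemma}

\begin{pf}
The expectation is the product of the expectations over the blocks $i\ge j'$ and over the primes with $\log p>y$. For $\log p\le y$ the numbers $x_r=p^{-s_r}$ are bounded, and
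$$\log\cL_p(s_r,m)=\leg mp\frac{\lambda(p)x_r}{\sqrt p}+\leg mp^2\frac{(\lambda(p)^2-2)x_r^2}{2p}+O(p^{-3/2}).$$
So the Euler product over a block has bounded moments of each fixed order, and so has $e^{|\cP_i|}$. By (\ref{trunc}), replacing $E_i(-\cP_i)$ by $e^{-\cP_i}$ changes the expectation over the block by $O(e^{-2i})$. That expectation is therefore $\prod_p(1+c_p/p+O(p^{-3/2}))+O(e^{-2i})$, where
$$c_p=\frac{\lambda(p)^2}2\Big(\sum_rx_r-\nu\Big)^2+\frac{\lambda(p)^2-2}2\sum_rx_r^2.$$
Since $\sum|c_p|/p\ll1$ in each block, the product over all blocks is $\ll\exp(\Re\sum_{\log p\le y}c_p/p)$. At $s_1=0$, $\nu=1$ all factors are positive and bounded below, so this is also a lower bound up to a constant.

Let $c_p^0$ be defined like $c_p$, but without the term $-\nu$. By (\ref{euler}), which holds for all the distributions in question, the primes with $\log p>y$ contribute $\cZ_\nu\exp(-\sum_{\log p\le y}c_p^0/p+O(1))$. Finally
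$$c_p-c_p^0=-\frac{\nu^2}2\lambda(p)^2+O\Big(\min\Big\{1,\sum_r|s_r|\log p\Big\}\Big).$$
Summing this with weight $1/p$ over $\log p\le y$ gives the result.
\end{pf}

Fix a smooth real function $\varphi$ supported in $[1,2]$ with $\int\varphi=1$ and $\int x\varphi(x)dx=0$. Then $\varrho(s)=\int\varphi(x)e^{-xs}dx=1+O(s^2)$ near $0$. For $r=1,2$ put
$$S_j^{(r)}(m)=\frac1{2\pi i}\int_{(1)}\cL(s,m)X^s\varrho(y_js)\frac{ds}{s^r},\qquad U_j^{(r)}=S_j^{(r)}-S_{j-1}^{(r)}.$$
Only terms with $n<Xe^{-y_j}$ occur in $S_j^{(r)}$. In particular $S_0^{(r)}=0$.

\begin{lemma}\label{second}
For large $X$, $J<j\le j_*$ and $r=1,2$ we have
$$\|U_j^{(r)}\cM_j\|_2\ll e^{-0.48j}\sqrt{\log X}.$$
Moreover $\|S_J^{(2)}\cM_J\|_2\ll e^{1.01J}\sqrt{\log X}$ and $\|S_J^{(1)}\cM_J\|_2=o(1)$.
\end{lemma}

\begin{pf}
Each of the sums is $S_j^{(r)}-S_i^{(r)}$ with $0\le i<j$, where $j=J$ in the last two cases. It is of the form $I$ in Lemma \ref{li}(b), with $Y=Xe^{-y_j}$ and
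$$\kappa(s)=e^{y_js}\,\frac{\varrho(y_js)-\varrho(y_is)}{s^r}.$$
This is the Laplace transform of a smooth function supported in $[0,2\log X]$ which is $O(\log X)$ together with each of its derivatives. So $(\log X)^{-4}\kappa$ satisfies the hypothesis of that lemma uniformly. Expanding $\cM_j^2$, we see that replacing $\langle\cdot\rangle$ by $\E$ in the mean square costs $O((\log X)^8e^{-y_j/2})$, which is negligible.

Write the expectation as a double integral over $\Re s_1=\Re s_2=1/\log X$. There Lemma \ref{model} gives
$$\E\big[\cL(s_1,m)\cL(s_2,m)\cM_j^2\big]\ll\frac{(1+y_j|s_1|+y_j|s_2|)^{O(1)}}{y_{j'}^2\,|s_1+s_2|}.$$
The kernel of $U_j^{(r)}$ is $\ll_By_j^2(1+y_j|s|)^{-B}$. The integral is therefore $\ll j\,y_j^3/y_{j'}^2\ll je^{-0.98j}\log X$.

The kernel of $S_J^{(r)}$ is $\ll_B|s|^{-r}(1+y_J|s|)^{-B}$, and $|s_1+s_2|^{-1}\le\log X$. For $r=2$ the integral is $\ll(\log X)^3/y_{J'}^2\ll e^{2.02J}\log X$. For $r=1$ it is $\ll J^2(\log X)/y_{J'}^2=o(1)$.
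\end{pf}

We now introduce the normalized head and tail
$$\mathcal H=\frac{S_J^{(2)}\cM_J}{\sqrt{\log X}},\qquad\mathcal T=\frac{\cM_J}{\sqrt{\log X}}\sum_{J<j\le j_*}\big(|U_j^{(1)}|+|U_j^{(2)}|\big).$$
Let $\mathcal S$ be the set of $m\in[-2X,-X]$ such that $m\equiv1\pmod Q$ and $p^2\nmid m$ for all $p\le e^{10J}$.

\begin{lemma}\label{headtail}
For large $X$ we have $\langle1_{\mathcal S}|\mathcal H|\rangle\gg e^{J/2}$ and $\|1_{\mathcal G}\mathcal T\|_{4/7}\ll e^{-0.48J}$.
\end{lemma}

\begin{pf}
The congruence conditions defining $\mathcal S$ have a fixed modulus and density $\gg1$. Let $\E'$ be the expectation conditioned on them; Lemma \ref{model} applies to it. The function $\mathcal H$ is short. Poisson summation with a fixed smooth weight supported in $[-2,-1]$ therefore gives $\langle1_{\mathcal S}|\mathcal H|\rangle\gg|\E'\mathcal H|+o(1)$.

Let $a(s)=\E'[\cL(s,m)\cM_J]$. Moving the line of integration to $\Re s=-1/y_J$, and bounding $a'(0)$ by Cauchy's formula, we obtain from Lemma \ref{model} that
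$$\E'\big[S_J^{(2)}\cM_J\big]=a(0)\log X+O\big(y_J\,y_{J'}^{-1/2}\big),\qquad|a(0)|\gg y_{J'}^{-1/2}.$$
As $J$ is large, the first assertion follows.

On $\mathcal G$ we have $(\cM_J/\cM_j)^{4/5}\ll\prod_{J'\le i<j'}E_i(-\frac45\cP_i)$. The right side is short and everywhere positive. By (\ref{trunc}) and $\cosh x\le e^{x^2/2}$, its expectation is
$$\ll\exp\Big(\frac8{25}\sum_{y_{j'}<\log p\le y_{J'}}\frac{\lambda(p)^2}p\Big)\ll e^{8(j'-J')/25}.$$
Hence $\|1_{\mathcal G}\cM_J/\cM_j\|_{4/5}\ll e^{0.41(j-J)}$. Since $\frac74=\frac12+\frac54$, H\"older's inequality and Lemma \ref{second} give
$$\|1_{\mathcal G}U_j^{(r)}\cM_J\|_{4/7}\ll e^{-0.48J-0.07(j-J)}\sqrt{\log X}.$$
We sum over $j$ and $r$, using the subadditivity of $x^{4/7}$.
\end{pf}

It remains to bring in the $L$-function. Let $D\in\mathcal S$ be squarefree. Then $\chi_D$ is $1$ at all primes dividing $Q$, and $G\otimes\chi_D$ has level $MD^2$ and root number $\chi_D(-M)=-1$. By the functional equation,
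$$L'(\tfrac12,G\otimes\chi_D)=\frac1{2\pi i}\int_{(1)}\cL(s,D)X^s\,\Xi_D(s)\frac{ds}{s^2},$$
where
$$\Xi_D(s)=2\Big(\frac{|D|\sqrt M}{2\pi X}\Big)^s\Gamma(1+s)\prod_{p|Q}L_p(\tfrac12+s,G)=\alpha+\beta_Ds+\cdots.$$
Here $\alpha>0$ is a constant and $\beta_D\ll1$. Define $\mathcal R(D)$ by
\begin{equation}\label{dec}
L'(\tfrac12,G\otimes\chi_D)=\alpha S_{j_*}^{(2)}(D)+\beta_DS_{j_*}^{(1)}(D)+\mathcal R(D).
\end{equation}
The kernel $\big(\Xi_D(s)-(\alpha+\beta_Ds)\varrho(y_{j_*}s)\big)/s^2$ of $\mathcal R(D)$ is regular at $0$. On the imaginary axis it is $y_{j_*}^4$ times a function concentrated at $0$. By (\ref{point}),
$$\mathcal R(D)\ll(\log X)^{1/5}\,V^\sharp(D;\log X,0).$$
Lemma \ref{li}(a) then shows that $|\mathcal R(D)|\le(\log X)^{1/4}$ with $o(X)$ exceptions.

On $\mathcal G$ we have $\cM_J\ll\exp(-\sum_{i\ge J'}\cP_i)$, and the sum in the exponent has mean square $\ll\log\log X$. So $\cM_J\le(\log X)^{1/8}$ on $\mathcal S\cap\mathcal G$ with $o(X)$ exceptions. In view of Lemma \ref{second}, all but $o(X)$ of the squarefree $D\in\mathcal S\cap\mathcal G$ satisfy
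\begin{equation}\label{small}
\big(|\mathcal R(D)|+|S_J^{(1)}(D)|\big)\cM_J(D)\le e^{-J}\sqrt{\log X}.
\end{equation}

\medskip
Let $\mathcal V$ be the set of squarefree $D\in\mathcal S\cap\mathcal G$ which satisfy (\ref{small}) and $L'(\frac12,G\otimes\chi_D)=0$. By (\ref{dec}) we have $|\mathcal H|\ll\mathcal T+e^{-J}$ on $\mathcal V$. H\"older's inequality and Lemmas \ref{second} and \ref{headtail} give
$$\langle1_{\mathcal V}|\mathcal H|\rangle\le\|1_{\mathcal V}\mathcal H\|_{4/7}^{2/5}\,\|\mathcal H\|_2^{3/5}\ll e^{(-0.192+0.606)J}=e^{0.414J}.$$
For large $J$, Lemma \ref{headtail} therefore yields $\langle1_{\mathcal S\setminus\mathcal V}|\mathcal H|\rangle\gg e^{J/2}$. By Cauchy--Schwarz,
$$\#(\mathcal S\setminus\mathcal V)\gg e^{-1.02J}X.$$
On the other hand, only $O(e^{-10J}X)$ elements of $\mathcal S$ are not squarefree. By (\ref{good}), only $O(e^{-10J}X)+o(X)$ lie outside $\mathcal G$, and only $o(X)$ of the others violate (\ref{small}). All remaining $D\in\mathcal S\setminus\mathcal V$ have $L'(\frac12,G\otimes\chi_D)\ne0$. Once $J$ is fixed large enough there are $\gg X$ of them, and Proposition \ref{nv} is proved.

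\end{document}
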